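\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Scissors Congruences Between Tetrahedra]{The Scissors Congruences
Between Tetrahedra Fall into Finitely Many Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the pairs of scissors congruent tetrahedra form finitely many
algebraic families. So do the tetrahedra that can be cut up and reassembled
into a cube, and these include every tetrahedron that tiles space.
Outside a hypersurface, the only scissors congruences between tetrahedra
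are those given by the Regge symmetries.
\end{abstract}

\maketitle

%****************************************************************************
\section{Introduction}

We will prove a finiteness theorem for the question behind Hilbert's third
problem: which tetrahedra can be cut into finitely many polyhedra and
reassembled to form one another, or to form a cube?

Number the vertices of a Euclidean tetrahedron $T$, and let $\ell,\theta\in\R^6$
list its edge lengths and dihedral angles. By theorems of Dehn~\cite{dehn} and
Sydler~\cite{sydler}, two polyhedra are scissors congruent if and only if they
have the same volume and the same Dehn invariant. For $T$ this invariant is
$\sum_e\ell_e\otimes\theta_e\in\R\otimes_\Z(\R/\pi\Z)$, and for a cube it is zero.
Call $k\in\Z^6$ a {\em relation} for $T$ if $k\cdot\theta\in\pi\Z$. Call
$(k,k')\in\Z^{12}$ a relation for a pair $(T,T')$ if
$k\cdot\theta+k'\cdot\theta'\in\pi\Z$.
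Since tensoring with $\R$ is exact, the Dehn invariant of $T$ vanishes exactly
when $\ell$ is a real linear combination of relations. Likewise $T$ and $T'$ have
the same Dehn invariant exactly when $(\ell,-\ell')$ is a real linear combination
of relations.

The criterion allows relations of any size, so it leaves room for infinitely many
unrelated examples, even a dense set of them. Our main result is that large
relations are never needed.

\begin{theorem}
\label{main}
There is an absolute constant $N$ with the following properties.
\begin{enumerate}
\item Two tetrahedra of the same volume are scissors congruent if and only if
$(\ell,-\ell')$ is a real linear combination of relations whose entries are at
most $N$ in absolute value.
\item A tetrahedron is scissors congruent to a cube if and only if $\ell$ is a
real linear combination of relations whose entries are at most $N$ in absolute
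value.
\end{enumerate}
\end{theorem}

For a subgroup $\Lambda\subset\Z^{12}$, the {\em family} of $\Lambda$ is the set
of pairs of tetrahedra of equal volume for which every element of $\Lambda$ is a
relation and $(\ell,-\ell')\in\R\Lambda$. Families of single tetrahedra are
defined in the same way from subgroups of $\Z^6$. A family is described by
algebraic equations and inequalities in the edge lengths, and it may consist of
finitely many shapes.

\begin{cor}
\label{families}
The pairs of scissors congruent tetrahedra form a finite union of families, and
hence a closed semialgebraic subset of the space of pairs of tetrahedra.
Up to similarity, the tetrahedra scissors congruent to a cube form a finite union
of families of dimension at most~$2$. Every tetrahedron that tiles space lies in
one of the latter.
\end{cor}

We can also identify the largest families. A {\em Regge symmetry} is one of the
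$144$ linear maps of $\R^6$ that permute the perimeters of the four faces among
themselves, and the lengths of the three $4$-cycles among themselves. Only $24$
of them come from renumbering the vertices. Tetrahedra related by a Regge
symmetry are scissors congruent~\cite{ponzano,roberts}.

\begin{theorem}
\label{regge}
There is a nonzero polynomial $H$ in six variables such that if $H(\ell)\ne0$,
then every tetrahedron scissors congruent to $T$ is the image of $T$ under a
Regge symmetry.
\end{theorem}

Examples of tetrahedra scissors congruent to a cube go back to Hill~\cite{hill},
and the question of which tetrahedra tile space goes back to Aristotle
(see~\cite{senechal}). The classification results begin with rational angles.
Conway and Jones~\cite{conway} showed how to solve trigonometric equations in
rational multiples of $\pi$. Poonen and Rubinstein~\cite{pr} carried this out for
the equation
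\begin{equation}
\label{sines}
\sin\alpha_1\sin\alpha_2\sin\alpha_3=\sin\beta_1\sin\beta_2\sin\beta_3
\end{equation}
that governs concurrent diagonals of a regular polygon. Besides the trivial
solutions they found four one-parameter families and $65$ sporadic solutions.
With Kedlaya and Kolpakov~\cite{kkpr}, they later showed that the tetrahedra with
rational dihedral angles form two one-parameter families and $59$ sporadic
examples. These are the tetrahedra whose relations have rank~$6$.
Chentouf and Sun~\cite{chentouf} proved that only finitely many shapes with Dehn
invariant zero have relations of rank~$1$. We know of no earlier finiteness
theorem covering all ranks, or covering pairs.

As we will see, a tetrahedron gives a solution of the analogue of~(\ref{sines})
with four sines on each side. Vanishing of the Dehn invariant means that a torsion
coset of a torus is tangent to a certain variety. Tangencies of this kind have been
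studied for curves by March\'e and Maurin~\cite{marche}, and for one-dimensional
subtori by Amoroso, Sombra and Zannier~\cite{asz}.
Since the angles may be irrational, sums of roots of unity are no longer enough,
and the main task is to bound heights. Our bound rests on one observation:
when a tetrahedron of volume~$1$ degenerates, at any valuation, its edge lengths
grow only in the directions of relations that its angles come close to satisfying.
We exploit this one place at a time, in the spirit of Runge's method, and we
approximate large relations by small ones as Habegger does in~\cite{habegger}.
Finiteness then follows by the counting strategy of Pila and Zannier~\cite{pz}.

Unlike~\cite{pr} and~\cite{kkpr}, we do not list the families. The proof does not
give values for $N$ or $H$, and we have not decided whether a two-dimensional
family of tetrahedra scissors congruent to a cube exists.

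%****************************************************************************
\section{A tetrahedron as eight points on a line}
\label{eight}

We first express the angles and the volume in terms of one quadratic polynomial.
Let $\Omega$ consist of eight sets of edges: the four triangles, to which we give
the sign $\eps_\omega=1$, and the three $4$-cycles and the empty set, to which we
give the sign $\eps_\omega=-1$. Put $x_\omega=\sum_{e\in\omega}\ell_e$.
Each edge lies in two sets of each sign, so
\begin{equation}
\label{balance}
\sum_\omega\eps_\omega=0,\qquad\sum_\omega\eps_\omega x_\omega=0.
\end{equation}
The differences $x_\omega-x_{\omega'}$ with $\eps_\omega\ne\eps_{\omega'}$ are, up
to sign, the sixteen linear forms $\ell_{ij}+\ell_{jk}\pm\ell_{ik}$.
Let $\mathcal F$ be the set of these forms. They are positive on every tetrahedron,
and they span the dual of $\R^6$. In particular the $x_\omega$ satisfy no linear
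relations beyond~(\ref{balance}) and $x_\emptyset=0$. Let
$$P_\pm(t)=\prod_{\eps_\omega=\pm1}(t-x_\omega),\qquad Q(t)=P_+(t)-P_-(t).$$
By~(\ref{balance}), $Q$ has degree at most~$2$. Its coefficient of $t^2$ is
$$A=-\tfrac12\sum_\omega\eps_\omega x_\omega^2
=2(\ell_{12}\ell_{34}+\ell_{13}\ell_{24}+\ell_{14}\ell_{23}).$$

The polynomial $Q$ comes from the work of Ponzano and Regge~\cite{ponzano}, and the
next lemma is a form of a theorem of Rudenko~\cite{rudenko}. We include a direct
proof.

\begin{lemma}
\label{model}
For a tetrahedron $T$, the roots $t_+,t_-$ of $Q$ are not real. Number them so that
$\operatorname{Im}t_+>0$, and put $u_\omega=(t_+-x_\omega)/(t_--x_\omega)$. Then
$$A(t_+-t_-)=24i\vol(T),\qquad
\exp(-2i\theta_e)=\prod_{\omega\ni e}u_\omega^{\eps_\omega}.$$
\end{lemma}

\begin{proof}
By symmetry we may take $e$ to be the edge $12$. Write $a,b,p,q,r,s$ for
$\ell_{12},\ell_{34},\ell_{13},\ell_{23},\ell_{14},\ell_{24}$, and put
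$\sigma=(p+q+r+s)/2$, $\kappa=(p+r-q-s)/2$ and $\tau=t-\sigma$.
Separating the sets $\omega$ that contain $e$ from those that do not, we get
$P_+=F_1F_2$ and $P_-=G_1G_2$, where
\begin{align*}
F_1&=(\tau-a)^2-(p+q-r-s)^2/4,& F_2&=(\tau-b)^2-\kappa^2,\\
G_1&=(\tau-a-b)^2-(q+r-p-s)^2/4,& G_2&=\tau^2-\sigma^2.
\end{align*}
Let $t$ be a root of $Q$. It is not one of the $x_\omega$, because no form in
$\mathcal F$ vanishes. So we may put $y=F_1/G_1=G_2/F_2$.
With $m=a^2+(p+q)(r+s)$ and $n=a^2+(p-q)(r-s)$, the equations
$F_1-G_2=y(G_1-F_2)$ and $G_2=yF_2$ read
\begin{equation}
\label{twoeq}
2a\bigl(\tau-y(\tau-b)\bigr)=m-ny,\qquad\tau^2-y(\tau-b)^2=\sigma^2-\kappa^2y.
\end{equation}
Substituting these in the identity
$(\tau-y(\tau-b))^2-(1-y)(\tau^2-y(\tau-b)^2)=b^2y$ shows that $y$ is a root of
$$f(y)=(m-ny)^2-4a^2(1-y)(\sigma^2-\kappa^2y)-4a^2b^2y=\alpha y^2+2\beta y+\gamma,$$
where
\begin{align*}
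\alpha&=\bigl(a^2-(p-q)^2\bigr)\bigl(a^2-(r-s)^2\bigr),\\
\gamma&=\bigl((p+q)^2-a^2\bigr)\bigl((r+s)^2-a^2\bigr),\\
\beta&=a^2(p^2+q^2+r^2+s^2-2b^2)-a^4-(p^2-q^2)(r^2-s^2).
\end{align*}
Let $h$ and $h'$ be the distances from vertices $3$ and $4$ to the line $12$.
Heron's formula gives $\sqrt{\alpha\gamma}=4a^2hh'$. Computing $b^2$ in cylindrical
coordinates about that line gives $\beta=4a^2hh'\cos\theta_e$.
So the roots of $f$ are $y_\pm=-\sqrt{\gamma/\alpha}\,\exp(\mp i\theta_e)$.

The first equation in~(\ref{twoeq}) can be written
$$2a\tau=n+2ab+\frac{\mu}{1-y},\qquad\mu=2(ps+qr-ab),$$
and $\mu>0$ by Ptolemy's inequality. Hence $t$ is not real, and $t_\pm$ corresponds
to $y_\pm$. The formula for $\theta_e$ is now the statement that
$y_+/y_-=\exp(-2i\theta_e)$. Finally, $f(1)=\mu A$ and
$6\vol(T)=ahh'\sin\theta_e$, so
$$2a(t_+-t_-)=\frac{\mu\alpha(y_+-y_-)}{f(1)}
=\frac{8ia^2hh'\sin\theta_e}{A}=\frac{48ia\vol(T)}{A}.\qedhere$$
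\end{proof}

If $\alpha_\omega$ denotes the argument of $t_+-x_\omega$, then the equality
$|P_+(t_+)|=|P_-(t_+)|$ says that $\prod(\sin\alpha_\omega)^{\eps_\omega}=1$.
This is the four-sine analogue of~(\ref{sines}) mentioned above.

%****************************************************************************
\section{Zero as a sum of tensors}
\label{tensors}

It is convenient to prove finiteness in a general setting. Let $X$ be a
quasi-projective variety over $\Qbar\subset\C$, with morphisms
$u\colon X\to\Gm^n$ and $\xi\colon X\to\mathbb A^n$.
For $k\in\Z^n$ write $u^k=\prod u_j^{k_j}$. For a subgroup $\Lambda\subset\Z^n$, let
$Z_\Lambda$ be the closed subvariety of $X$ defined by
$$u^k=1\ \text{ for all }k\in\Lambda,\qquad\xi\in\C\Lambda.$$
The union $Z=\bigcup_\Lambda Z_\Lambda(\C)$ is the set of points at which
$\sum\xi_j\otimes u_j$ is zero in $\C\otimes_\Z\C^*$.

\begin{defn}
The triple $(X,u,\xi)$ is {\em admissible} if it has the following two properties.
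\begin{enumerate}
\item[(A1)] The form $\sum\xi_j\,du_j/u_j$ vanishes on the smooth locus of every
subvariety of $X_\C$.
\item[(A2)] There is a finite set $E\subset\Z^n$ with the following property.
Let $F\supset\Qbar$ be a field with a nonarchimedean absolute value that is trivial
on $\Qbar$, and let $\mathcal O$ be its valuation ring. At any point of $X(F)$,
the vector $\xi$ is the sum of a vector in $\mathcal O^n$ and an $F$-linear
combination of those $k\in E$ for which $|u^k-1|<1$.
\end{enumerate}
\end{defn}

\begin{theorem}
\label{general}
If $(X,u,\xi)$ is admissible, then $Z$ is the union of finitely many of
the~$Z_\Lambda(\C)$.
\end{theorem}

For example, let $X$ be defined by $\prod(\sin\alpha_j)^{\eps_j}=1$, where the
$\eps_j$ are any signs and $u_j=\exp(i\alpha_j)$, and let
$\xi_j=\eps_j\cot\alpha_j$. Differentiating the equation gives (A1). Property (A2)
holds because $|\xi_j|>1$ implies $|u_j^2-1|<1$. Here $Z$ contains all solutions in
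rational multiples of $\pi$. So Theorem~\ref{general} extends the qualitative part
of the classification in~\cite{pr} to all solutions with
$\sum\eps_j\cot\alpha_j\otimes\alpha_j=0$.

Write $h$ for the absolute logarithmic Weil height on affine space.
We will use three known results.
\begin{enumerate}
\item[(M)] (Masser~\cite{masser}, with Dobrowolski's lower bound for
heights~\cite{dobrowolski}.) There is $c=c(n)$ such that if $y\in(\Qbar^*)^n$
generates a field of degree $D$, then $\{k\in\Z^n:y^k=1\}$ is generated by vectors
with entries at most $c\,(D(1+h(y)))^c$ in absolute value.
\item[(PW)] (Pila and Wilkie~\cite{pw}.) Let $(M_B)$ be a family of subsets of
$\R^n$ definable in the o-minimal structure $\R_{\rm an,exp}$, and let $\delta>0$.
There is $c$ such that for all $B$ and all $R\ge1$, at most $cR^\delta$ points of
$M_B\cap\Z^n\cap[-R,R]^n$ lie on no connected infinite semialgebraic subset of~$M_B$.
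\item[(Ax)] (Ax~\cite{ax}.) If $\gamma$ is an analytic semialgebraic arc in $\R^n$,
then the Zariski closure of $\exp(2\pi i\gamma)$ in $\Gm^n$ is a translate of a
subtorus.
\end{enumerate}

The proof needs three lemmas. In all of them $(X,u,\xi)$ is admissible, and $V$ is
an irreducible locally closed subvariety of $X$ over $\Qbar$. We let
$$\Lambda_0=\{k\in\Z^n:u^k=1\text{ on }V\},$$
choose an integer matrix $\varphi$ whose kernel in $\Q^n$ is $\Q\Lambda_0$, and put
$\eta=\varphi\xi$, viewed as a function on $V$.

\begin{lemma}
\label{fibers}
Let $Y$ be an irreducible subvariety of $V_\C$ on which $\eta$ is constant.
If $Y$ meets $Z$, then $Y\subset Z$.
\end{lemma}

\begin{proof}
Let $P\in Y\cap Z$. We can write $\xi(P)=\sum c_ik_i$, where the $c_i\in\C$ are
linearly independent over $\Q$, and the $k_i\in\Z^n$ satisfy $u(P)^{k_i}=1$.
On $Y$ we have $\xi-\xi(P)\in\C\Lambda_0$, so (A1) gives
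$\sum c_i\,d\log u^{k_i}=0$. Taking residues on a normal complete model of $Y$
shows that no $u^{k_i}$ has a zero or a pole. Hence each $u^{k_i}$ is constant on
$Y$, and so equals~$1$. Thus $Y\subset Z_\Lambda$, where $\Lambda$ is generated by
$\Lambda_0$ and the $k_i$.
\end{proof}

\begin{lemma}
\label{height}
Suppose that $V$ is a closed subvariety of an affine space, and that $\Qbar(V)$ is
algebraic over $\Qbar(\eta)$. There are a dense open subset $U\subset V$ and a
constant $C$ such that
$$h(P)\le C\log R\qquad\text{for all }P\in(U\cap Z_\Lambda)(\Qbar),$$
whenever $R\ge2$ and $\Lambda$ is generated by vectors with entries at most $R$ in
absolute value.
\end{lemma}

\begin{proof}
The constants below, and the successive shrinkings of $U$, do not depend on $P$,
$\Lambda$ or $R$. Sums over $v$ run over the places of a sufficiently large number
field, weighted so that $h(y)=\sum_v\log^+|y|_v$. For vectors, $|\cdot|_v$ is the
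maximum norm. Functions are evaluated at $P$ unless we say otherwise.

We may replace $\Lambda$ by $\Lambda+\Lambda_0$. Call a subset $S\subset E$
{\em good} if $\Q S\cap\Q\Lambda\subset\Q\Lambda_0$, and {\em bad} otherwise.
The empty set is good, and a bad set is not contained in $\Lambda_0$.
For each $S$ fix an integer matrix $\varphi_S$ with kernel $\Q S$.
Shrink $U$ so that each function $u^k-1$ with $k\in E$, and each coordinate of each
$\varphi_S\xi$, vanishes either everywhere or nowhere on $U$. For bad $S$ put
$$\lambda_{S,v}=\min_{k\in S}\log^+\frac1{|u^k-1|_v},$$
which is then finite.

\medskip
\noindent{\em Step 1: }
There are numbers $c_v\ge0$ with $\sum_vc_v\le C_1$ such that
\begin{equation}
\label{local}
\min_{S\text{ good}}\log^+|\varphi_S\xi|_v\le C_2\sum_{S\text{ bad}}\lambda_{S,v}+c_v.
\end{equation}

We may assume that the left side is positive. For good $S$, let $f_S$ be a
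coordinate of $\varphi_S\xi$ that is largest at $P$ and $v$. For bad $S$, let $g_S$
be the largest of the $u^k-1$ with $k\in S$. Regard the $f_S$ and $g_S$ as nonzero
elements of $\Qbar(V)$, and let $\mathcal A$ be the $\Qbar$-algebra generated by
their reciprocals.

We claim that the $1/f_S$ generate the unit ideal of $\mathcal A$. If not, they lie
in a maximal ideal, which is the center of a discrete valuation of the fraction
field of $\mathcal A$. Extending this valuation gives an absolute value on
$\Qbar(V)$, trivial on $\Qbar$, with all $|f_S|>1$ and all $|g_S|\ge1$.
Apply (A2) to the generic point of $V$, and let $S=\{k\in E:|u^k-1|<1\}$.
Then $|\varphi_S\xi|\le1$, so $S$ cannot be good. But $S$ cannot be bad either,
since that would give $|g_S|<1$. This proves the claim.

Thus $1=\sum p_S/f_S$, where the sum is over good $S$ and the $p_S$ are polynomials
in the generators of $\mathcal A$. Only finitely many such identities are needed,
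because there are finitely many ways to choose the good sets, the $f_S$ and the
$g_S$. At $P$ we have $|1/f_S|_v<1$ and $\log^+|1/g_S|_v=\lambda_{S,v}$.
Evaluating the identity at $P$ gives~(\ref{local}), with $c_v$ accounting for the
coefficients of the $p_S$ and, at archimedean places, their number.

\medskip
\noindent{\em Step 2: } We have
\begin{equation}
\label{global}
h(\eta)\le C_2\sum_{S\text{ bad}}\sum_v\lambda_{S,v}+C_3\log R.
\end{equation}

If $S$ is good, then $\varphi$ vanishes on $\Q\Lambda\cap\ker\varphi_S$. So there is
a rational matrix $N_S$ with $\varphi=N_S\varphi_S$ on $\Q\Lambda$. By Cramer's rule
we can take its entries to have height $O(\log R)$. Since $\xi\in\C\Lambda$, we get
$\eta=N_S\varphi_S\xi$ for every good $S$. Hence $\log^+|\eta|_v$ exceeds the left
side of~(\ref{local}) by at most $c'_v$, where $\sum_vc'_v=O(\log R)$.
Now sum over~$v$.

\medskip
\noindent{\em Step 3: } Fix an integer $q\ge2$. After shrinking $U$ in a way that
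depends on $q$, we have for every bad $S$
\begin{equation}
\label{gcd}
\sum_v\lambda_{S,v}\le\frac{C_4}{q}\,h(P)+C_5(q),
\end{equation}
where $C_4$ does not depend on $q$.

Fix $s_1,\ldots,s_r\in\Z S$ whose images form a basis of $\varphi(\Z S)$.
Since $S$ is bad and $\Lambda_0\subset\Lambda$, there are rational numbers $a_i$
with $\max|a_i|=1$ and $\sum a_is_i\in\Q\Lambda$. By Dirichlet's theorem there are
integers $d$ and $p_i$ with $1\le d\le q^r$ and $|da_i-p_i|\le1/q$.
The $p_i$ are not all zero, so $k=\sum p_is_i$ is not in $\Lambda_0$.
Moreover $k$ belongs to a finite set depending only on $q$, so we can shrink $U$ to
ensure that $u^k\ne1$.

The function $k'\mapsto h(u^{k'})$ extends to a seminorm on $\Q^n$ that vanishes on
$\Q\Lambda$. Therefore
$$h(u^k)\le\frac1q\sum_ih(u^{s_i})\le\frac{C_4}{q}\,(1+h(P)).$$
On the other hand, $k$ is an integer combination of elements of $S$, with
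coefficients bounded in terms of $q$. So
$\log^+(1/|u^k-1|_v)\ge\lambda_{S,v}$ at the finite places, and the same holds up to
a constant depending on $q$ at the archimedean places. The sum over $v$ of the left
side is $h(u^k-1)\le h(u^k)+\log2$. This proves~(\ref{gcd}).

\medskip
Finally, each affine coordinate on $V$ satisfies a polynomial equation over
$\Qbar[\eta]$. Removing the zeros of the leading coefficients, we get
$h(P)\le C_6(1+h(\eta))$ on $U$. By~(\ref{global}) and~(\ref{gcd}),
$$h(P)\le\frac{C_7}{q}\,h(P)+C_8(q)\log R,$$
with $C_7$ independent of $q$. Take $q\ge2C_7$.
\end{proof}

\begin{lemma}
\label{finite}
In the situation of Lemma~\ref{height}, the set $U\cap Z$ is finite.
\end{lemma}

\begin{proof}
A variety of positive dimension has algebraic points of unbounded height. So by
Lemma~\ref{height},
\begin{equation}
\label{each}
U\cap Z_\Lambda\text{ is finite for every }\Lambda.
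\end{equation}
In particular every $P\in U\cap Z$ is algebraic. Let $R\ge2$ be the least integer
such that $P\in Z_\Lambda$, with $\Lambda$ generated by the rows of an $n\times n$
integer matrix $B$ whose entries are at most $R$ in absolute value.
By~(\ref{each}) it is enough to bound $R$ independently of $P$.

Let $K$ be a number field over which $U$, $u$ and $\xi$ are defined, and let
$D=[K(P):K]$. By (M) and Lemma~\ref{height}, $R\le C(D\log R)^C$ for some constant
$C$. Hence $D\ge cR^{2\delta}$ for some positive constants $c$ and $\delta$.

For any real $n\times n$ matrix $B$, let $W_B$ be the set of
$(P',\zeta)\in U(\C)\times\C^n$ such that
$$0\le\operatorname{Re}\zeta_j<1,\qquad\exp(2\pi i\zeta)=u(P'),\qquad B\zeta\in\R^n,$$
and such that $\xi(P')$ is in the complex row space of $B$. Let $M_B\subset\R^n$ be
the image of $W_B$ under $(P',\zeta)\mapsto B\zeta$. Both families are definable in
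$\R_{\rm an,exp}$.

Return to the matrix $B$ attached to $P$. Each of the $D$ conjugates of $P$ over $K$
gives a point of $W_B$ whose image is an integer vector with entries at most $nR$ in
absolute value. The fiber of $W_B$ over an integer vector is finite,
by~(\ref{each}), and the finite fibers in a definable family have bounded size.
So $M_B$ contains $\gg R^{2\delta}$ such integer vectors. If $R$ is large, then by
(PW) one of them, say $m$, lies on a connected infinite semialgebraic subset
of~$M_B$. We will show that this is impossible.

By curve selection~\cite[Proposition~8.1.13]{bcr}, there is a nonconstant analytic
semialgebraic arc $\gamma\colon(-1,1)\to\R^n$ with $\gamma(0)=m$ and
$\gamma((0,1))\subset M_B$. By definable choice and analytic cell
decomposition~\cite{vddm}, $\gamma$ lifts on some interval to an analytic arc in
$W_B$. Let $Y\subset U_\C$ be the Zariski closure of the points $P'$ on the lifted
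arc. It is irreducible.

Let $\psi\colon Y\to\Gm^n$ have as its coordinates the functions $u^b$, where $b$
runs over the rows of $B$. The Zariski closure $G$ of $\psi(Y)$ is the closure of a
piece of $\exp(2\pi i\gamma)$, and hence of all of it, by analytic continuation.
So $G$ has positive dimension and contains $\exp(2\pi im)=1$. By (Ax), it is a
subtorus.

On $Y$ we can write $\xi=wB$, where $w$ is a row vector of regular functions.
Then (A1) says that $\sum w_j\,d\psi_j/\psi_j=0$. Since $\psi\colon Y\to G$ is
dominant, $w$ annihilates the Lie algebra of $G$. In other words $w\in\C\Gamma$,
where $\Gamma\subset\Z^n$ is the group of characters trivial on $G$.
For $k\in\Gamma$ we have $u^{kB}=\psi^k=1$ on $Y$. Thus $Y\subset Z_{\Gamma B}$.
As $\dim Y>0$, this contradicts~(\ref{each}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Each $Z_\Lambda$ is defined over $\Qbar$, so $Z$ has the same Zariski closure as its
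set of algebraic points. It therefore suffices to prove the following, and apply it
to the components of the closure: if the algebraic points of $V\cap Z$ are dense in
$V$, then $V$ is contained in some $Z_\Lambda$.

We use induction on $\dim V$, the case of a point being clear. Let $\dim V>0$.
We may shrink $V$ and assume it is affine. By Lemma~\ref{finite}, $\Qbar(V)$ is not
algebraic over $\Qbar(\eta)$. Take a model $W$ of the algebraic closure of
$\Qbar(\eta)$ in $\Qbar(V)$. After shrinking $V$ and $W$, we get a surjective
morphism $g\colon V\to W$ with $\dim W<\dim V$, whose geometric fibers are
irreducible and on which $\eta$ is constant. By Lemma~\ref{fibers}, $V\cap Z$ is a
union of fibers of $g$.

Choose an irreducible subvariety $V'\subset V$ of dimension $\dim W$ that dominates
$W$. The algebraic points of $V'\cap Z$ have dense image in $W$, so they are dense
in $V'$. By induction $V'(\C)\subset Z$. Hence $Z$ contains every fiber that meets
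$V'$, and so it contains a nonempty Zariski open subset of $V(\C)$. That subset has
a point lying in no proper subvariety of $V$ defined over $\Qbar$. The point lies in
some $Z_\Lambda$, and then $V\subset Z_\Lambda$.
\end{proof}

%****************************************************************************
\section{How can a tetrahedron degenerate?}
\label{degenerate}

We return to the notation of Section~\ref{eight}. Let $\mathcal T$ be the variety of
all $(\ell,t_+,t_-)\in\mathbb A^8$ such that
$$Q(t)=A(t-t_+)(t-t_-),\qquad A(t_+-t_-)=24i,\qquad
t_\pm\ne x_\omega\text{ for all }\omega.$$
By Lemma~\ref{model}, every tetrahedron of volume~$1$ gives a point of $\mathcal T$.
On $\mathcal T$ we have the functions
$$u_\omega=\frac{t_+-x_\omega}{t_--x_\omega},\qquad
\xi_\omega=\eps_\omega x_\omega\qquad(\omega\in\Omega).$$

\begin{lemma}
\label{admissible}
The triple $(\mathcal T,u,\xi)$ is admissible, with $E=\{0,\pm1\}^\Omega$.
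\end{lemma}

\begin{proof}
For $t=t_\pm$ we have $\prod(t-x_\omega)^{\eps_\omega}=1$. Together
with~(\ref{balance}), this gives
$$\sum\eps_\omega x_\omega\frac{d(t-x_\omega)}{t-x_\omega}
=t\sum\eps_\omega\frac{d(t-x_\omega)}{t-x_\omega}-\sum\eps_\omega\,d(t-x_\omega)=0.$$
Subtracting the two cases proves (A1), which here is Schl\"afli's formula.

For (A2), take a point of $\mathcal T(F)$. Write $y\equiv1$ to mean $|y-1|<1$, and
let $L\subset F^\Omega$ be the span of those $k\in E$ with $u^k\equiv1$.
Let $\mathbf e_\omega$ be the standard basis vectors. For $I\subset\Omega$, let
$\eps_I$ and $\xi_I$ be the vectors that agree with $\eps$ and $\xi$ on $I$ and are
zero elsewhere.

Since $u^\eps=1$, we have $\eps\in L$. So translating all ten numbers
$x_\omega,t_\pm$ by the same amount does not change $\xi$ modulo $L$, and it does not
change $u$. Translate and rescale so that $t_+=0$ and $t_-=1$. If $\rho$ is the
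original value of $|t_+-t_-|^{-1}$, then in the new coordinates
$$u_\omega=\frac{x_\omega}{x_\omega-1},\qquad P_+-P_-=A\,t(t-1),\qquad|A|=\rho^3.$$
We must show that $\xi$ is congruent modulo $L$ to a vector of norm at most $\rho$.

If $|x_\omega|>1$, then $u_\omega\equiv1$ and so $\mathbf e_\omega\in L$.
This settles the case $\rho\ge1$. Assume from now on that $\rho<1$.

Suppose that $c\in\mathcal O$ and $r\in|F^*|$ satisfy $\rho<r\le1$ and
$\min(|c|,|c-1|)\le r$. Let $I=\{\omega:|x_\omega-c|<r\}$. We claim that
\begin{equation}
\label{cluster}
\sum_{\omega\in I}\eps_\omega=0,\qquad
\Bigl|\sum_{\omega\in I}\eps_\omega x_\omega\Bigr|\le\rho,\qquad
\prod_{\omega\notin I}(c-x_\omega)^{\eps_\omega}\equiv1.
\end{equation}
Put $t=c+\varpi\tau$ with $|\varpi|=r$, and use the Gauss norm on $F[\tau]$.
Then $P_+-P_-$ has norm at most $\rho^3r$, while $P_-$ has norm at least $r^4$.
Factor $P_\pm=\kappa_\pm G_\pm K_\pm$, where
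$$G_\pm=\prod_{\omega\in I,\ \eps_\omega=\pm1}\Bigl(\tau-\frac{x_\omega-c}{\varpi}\Bigr),
\qquad
K_\pm=\prod_{\omega\notin I,\ \eps_\omega=\pm1}\Bigl(1-\frac{\varpi\tau}{x_\omega-c}\Bigr),$$
and $\kappa_\pm\in F^*$. These four polynomials have norm~$1$. So
$\kappa=\kappa_+/\kappa_-$ is a unit, and $\kappa G_+K_+$ is congruent to $G_-K_-$
modulo the ideal $\mathfrak a=\{y:|y|\le(\rho/r)^3\}$ of $\mathcal O$.

Reduce modulo the maximal ideal and compare the terms of lowest degree. This gives
$\deg G_+=\deg G_-$ and $\kappa\equiv1$, which are the first and third assertions
in~(\ref{cluster}). The second is trivial if $I$ is empty. Otherwise
$(\mathcal O/\mathfrak a)[\tau]/(G_-)$ is a local ring in which $K_+$ is a unit,
so $G_-$ divides $G_+$ modulo $\mathfrak a$. Both are monic of the same degree, so
they are congruent. Comparing their second coefficients gives
$|\sum_I\eps_\omega x_\omega|\le r(\rho/r)^3\le\rho$. This proves the claim.

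Now consider the indices with $|x_\omega|\le1$, and put
$r_\omega=\min(|x_\omega|,|x_\omega-1|)$. Those with $r_\omega>\rho$ are partitioned
into clusters
$$I=\{\omega':|x_{\omega'}-x_\omega|<r_\omega\}.$$
Within a cluster $u_{\omega'}/u_\omega\equiv1$, so
$\mathbf e_{\omega'}-\mathbf e_\omega\in L$. Apply~(\ref{cluster}) with $c=x_\omega$
and $r=r_\omega$. It shows that $\eps_I\in L$, and that $\xi_I$ is congruent modulo
$L$ to a vector of norm at most $\rho$. The indices with $|x_\omega|\le\rho$ need no
attention.

There remains the set $J=\{\omega:|x_\omega-1|\le\rho\}$. Here $\xi_J-\eps_J$ has
norm at most $\rho$, so it suffices to show that $\eps_J\in L$.
The set $J'=\{\omega:|x_\omega-1|<1\}$ is the disjoint union of $J$ and some
clusters, so it even suffices to show that $\eps_{J'}\in L$.
Using $P_+(1)=P_-(1)$ and~(\ref{cluster}) with $c=1$ and $r=1$, we find
$$\prod_{\omega\in J'}u_\omega^{\eps_\omega}
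=\prod_{\omega\in J'}x_\omega^{\eps_\omega}
\prod_{\omega\notin J'}(1-x_\omega)^{\eps_\omega}\equiv1,$$
as required.
\end{proof}

%****************************************************************************
\section{The finiteness of the families}

\begin{proof}[Proof of Theorem~\ref{main}]
The ``if'' statements follow from Sydler's theorem. For the converses we may scale
the volumes to~$1$. Define $M\colon\Z^6\to\Z^\Omega$ by
$(Mk)_\omega=\eps_\omega\sum_{e\in\omega}k_e$.
At the point of $\mathcal T$ given by a tetrahedron, Lemma~\ref{model} shows that
$$\xi=M\ell,\qquad u^{Mk}=\exp(-2i\,k\cdot\theta).$$
So if the Dehn invariant vanishes, the point lies in $Z$. By Lemma~\ref{admissible}
and Theorem~\ref{general}, it lies in $Z_\Lambda$ for one of finitely many fixed
groups $\Lambda$. Then $M^{-1}\Lambda$ consists of relations, and its real span
contains $\ell$. Any $N$ that bounds generators of the finitely many groups
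$M^{-1}\Lambda$ will do for part~(2).

For part~(1), apply the same argument to $\mathcal T\times\mathcal T$, with the
functions $(u,u')$ and $(\xi,-\xi')$ and the map $M\oplus M$. This triple is
admissible because each factor is.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{families}]
Only finitely many groups are generated by vectors with entries at most $N$ in
absolute value. Each family is closed, and it is semialgebraic by Lemma~\ref{model}.
In a family of single tetrahedra whose group has rank $c$, the edge lengths lie in a
linear space of dimension $c$, and the angles lie in finitely many affine spaces of
dimension $6-c$. The angles determine the tetrahedron up to similarity, so the
family of shapes has dimension at most $\min(c-1,6-c)\le2$.
Finally, a polyhedron that tiles space has Dehn invariant
zero~\cite{debrunner,lagarias}.
\end{proof}

%****************************************************************************
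\section{The general tetrahedron}

To prove Theorem~\ref{regge}, we locate the zeros and poles of the functions
$z_e=\exp(-2i\theta_e)$. By Lemma~\ref{model}, these are algebraic over $\C(\ell)$.

\begin{lemma}
\label{poles}
Let $\nu$ be a valuation on a finite extension of $\C(\ell,t_+,t_-)$ that extends
the order of vanishing along an irreducible hypersurface in $\C^6$.
If the hypersurface is $f=0$ with $f\in\mathcal F$, then
$\sum_e\nu(z_e)\ell_e=\pm f$. Otherwise $\sum_e\nu(z_e)\ell_e=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{model}, the linear form in question is the difference of the values of
$\sum_\omega\eps_\omega x_\omega\,\nu(t-x_\omega)$ at $t=t_+$ and $t=t_-$.
If $\nu(t)<0$, then all the $\nu(t-x_\omega)$ are equal and this sum is zero.
Suppose instead that $\nu(t)\ge0$, and that some $\nu(t-x_\omega)$ is positive.
Since $P_+(t)=P_-(t)$, so is $\nu(t-x_{\omega'})$ for some $\omega'$ of the opposite
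sign. Then the hypersurface is $x_\omega=x_{\omega'}$. The forms in $\mathcal F$ are
pairwise nonproportional, so no third index can be involved.

On this hyperplane $x_\omega$ is a root of $Q$. Up to sign, $Q'(x_\omega)$ is the
product of three of the remaining differences $x_\omega-x_{\omega''}$ minus the
product of the other three. These two triples are constrained only to have equal
sums, so $Q'(x_\omega)$ does not vanish identically. Hence exactly one root $t$ of
$Q$ reduces to $x_\omega$, and $\nu(t-x_\omega)=\nu(Q(x_\omega))=1$.
Similarly $\nu(t-x_{\omega'})=1$. This root contributes
$\pm(x_\omega-x_{\omega'})$, and the other contributes zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{regge}]
Consider the finitely many families of pairs in Corollary~\ref{families}, and project
each to its first vector $\ell$. A projection with empty interior, being
semialgebraic, lies in a hypersurface. Let $H$ vanish on all such projections.

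Let $\Lambda$ define a family whose projection contains an open set.
Then $\Q\Lambda$ maps onto the first factor $\Q^6$. If $(k,0)\in\Lambda$, then $z^k=1$
identically, so $f(k)=0$ for all $f\in\mathcal F$ by Lemma~\ref{poles}, and $k=0$.
Thus $\Q\Lambda$ maps injectively to the second factor. It follows that $\Lambda$ has
rank~$6$, and that there is $g\in\operatorname{GL}_6(\Q)$ with $\ell'=g\ell$
throughout the family.

On the open set, put $z'_e(\ell)=z_e(g\ell)$. Then $z^k{z'}^{k'}=1$ for all
$(k,k')\in\Lambda$, and $(\ell,-g\ell)\in\R\Lambda$. So for every valuation $\nu$ as
in Lemma~\ref{poles}, on a field that also contains the corresponding functions
of~$g\ell$,
$$\sum_e\nu(z_e)\ell_e=\sum_e\nu(z'_e)(g\ell)_e.$$
Applying the lemma to both sides shows that $f\mapsto f\circ g$ permutes the forms
$\pm f$ with $f\in\mathcal F$. As $\ell$ and $g\ell$ are both edge vectors of
tetrahedra, it permutes $\mathcal F$.

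The four perimeters are the only elements of $\mathcal F$ that are sums of three
elements of $\mathcal F$, as one sees by evaluating at the regular tetrahedron.
So $g$ permutes the other twelve forms, which are the differences
$x_{\omega'}-x_\omega$ with $\omega'$ a $4$-cycle and $\omega$ a triangle.
These are the vertices of the product of a $2$-simplex and a $3$-simplex.
Every affine symmetry of that polytope is given by a permutation of the three
$\omega'$ and a permutation of the four $\omega$. Since the twelve forms span the
dual of $\R^6$, the map $g$ is a Regge symmetry.
\end{proof}

%****************************************************************************
\end{document}
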